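\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{The $L^2$-torsion of mapping tori of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a \{finitely generated free\}-by-cyclic group has non-zero $L^2$-torsion exactly when its monodromy is exponentially growing. This is also exactly when it has a cofinal chain of finite index subgroups with exponential torsion growth in homology. Hyperbolic mapping tori of free group monomorphisms have non-zero $L^2$-torsion as well. The same argument shows that an automorphism with stretch factor $\lambda>1$ has virtual homological spectral radius at least $\sqrt{\lambda}$.
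\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a non-trivial finitely generated free group. The \emph{mapping torus} of a monomorphism $\psi\colon F\to F$ is the group
\[
M(\psi)=\langle F,t\mid t^{-1}xt=\psi(x),\ x\in F\rangle .
\]
We write $\pi\colon M(\psi)\to\Z$ for the homomorphism which kills $F$ and sends $t$ to $1$. These groups are coherent \cite{FH99} and residually finite \cite{BS05}, and they are hyperbolic unless they contain a Baumslag--Solitar group \cite{Mu21}. Linton \cite{Lin25} showed that they are the building blocks of a much larger class: a finitely generated mapping torus of a free group of any rank is relatively hyperbolic, and locally relatively quasi-convex, with respect to a canonical finite family of them. The building blocks have vanishing Euler characteristic and vanishing $L^2$-Betti numbers. The invariant expected to play the role of their volume is the $L^2$-torsion $\rho^{(2)}$, which is multiplicative under passing to finite index subgroups \cite{Lu02}. We are concerned here with the first question about this volume, namely when it is non-zero.

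Two classes of automorphisms are well understood. If $\psi$ is induced by a homeomorphism of a compact surface, then $M(\psi)$ is a $3$-manifold group, and L\"uck--Schick \cite{LS99} showed that $-\rho^{(2)}$ is a fixed positive multiple of the total volume of the hyperbolic pieces. If $\psi$ is polynomially growing, then $\rho^{(2)}=0$ by work of Clay \cite{Cl17}, and Andrew--Hughes--Kudlinska \cite{AHK24} showed that torsion in homology grows subexponentially along every Farber chain.

For a general exponentially growing automorphism there is no hyperbolic manifold to appeal to. Clay bounded $-\rho^{(2)}$ from above in terms of a relative train track map \cite{Cl17}. He also predicted that it is always positive, and showed that this would follow from a conjectural chain flare condition \cite{Cl21}. Our main theorem confirms the prediction by a different route. Call a descending chain of finite index subgroups of $G$ \emph{cofinal} if every finite index subgroup of $G$ contains one of its terms.

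\begin{theorem}\label{main}
Let $\psi$ be an automorphism of $F$ and let $G=M(\psi)$. The following are equivalent:
\begin{enumerate}
\item $\psi$ is exponentially growing.
\item $\rho^{(2)}(G)<0$.
\item There are a finite index subgroup $G'\leqslant G$ and a cofinal chain of finite index normal subgroups $G_j\lhd G'$ such that
\[
\liminf_{j\to\infty}\frac{\log|H_1(G_j;\Z)_{\mathrm{tors}}|}{[G:G_j]}>0 .
\]
\end{enumerate}
\end{theorem}

The new implications are those from (1) to (2) and (3). Since $L^2$-torsion is multiplicative, (2) gives another proof of the exponentially growing case of the finite index rigidity theorem of Gupta--Lazarovich \cite{GL26}. For hyperbolic groups we do not need $\psi$ to be surjective.

\begin{theorem}\label{thm:hyperbolic}
If $\psi\colon F\to F$ is a monomorphism and $M(\psi)$ is hyperbolic, then $\rho^{(2)}(M(\psi))<0$.
\end{theorem}

The lower bounds that we obtain for $-\rho^{(2)}$ depend on the index of a subgroup which we do not control, so they are not uniform in $\psi$. We do not treat non-hyperbolic mapping tori of non-surjective monomorphisms.

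\subsection{Homological eigenvalues}

Let $\psi$ be an automorphism. Its \emph{stretch factor} $\lambda$ is the largest exponential growth rate of a conjugacy class under iteration. If $U\leqslant M(\psi)$ has finite index and $\pi(U)=d\Z$ with $d>0$, then conjugation by an element of $U\cap\pi^{-1}(d)$ induces an automorphism $\psi_U$ of $H_1(U\cap F;\Z)$. This is the action on homology of a lift of $\psi^d$ to a finite cover. The \emph{normalised eigenvalues} of $U$ are the numbers $|\theta|^{1/d}$, where $\theta$ runs over the eigenvalues of $\psi_U$ with multiplicity.

Liu \cite{Liu20} showed that some normalised eigenvalue exceeds $1$ if $\psi$ comes from a pseudo-Anosov homeomorphism. Hadari \cite{Ha20} proved this independently for surfaces with boundary, and also for fully irreducible automorphisms. On the other hand, McMullen \cite{Mc13} showed that the supremum of the normalised eigenvalues can be strictly smaller than $\lambda$. We obtain bounds that depend only on $\lambda$.

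\begin{theorem}\label{thm:eigenvalues}
Let $\psi$ be an automorphism of $F$ with stretch factor $\lambda>1$.
\begin{enumerate}
\item The supremum of the normalised eigenvalues of the finite index subgroups of $M(\psi)$ is at least $\lambda^{1/2}$.
\item For every $r<\lambda^{1/4}$ there are a constant $\delta>0$ and a cofinal chain $(U_j)$ in $M(\psi)$ such that $U_j$ has at least $\delta\cdot\rk(U_j\cap F)$ normalised eigenvalues greater than $r$.
\end{enumerate}
\end{theorem}

\subsection{Quasi-convexity and one-relator groups}

Combined with \cite{Lin25}, Theorem \ref{thm:hyperbolic} shows that $L^2$-torsion detects the failure of local quasi-convexity.

\begin{corollary}\label{cor:lqc}
Let $G$ be a hyperbolic mapping torus of a free group of any rank. Then $G$ fails to be locally quasi-convex if and only if it has a finitely generated $L^2$-acyclic subgroup with non-zero $L^2$-torsion.
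\end{corollary}

According to the recent preprint \cite{OAI26}, which builds on work of Kielak--Linton \cite{KL24}, hyperbolic one-relator groups are virtually free-by-cyclic. The next corollary is the only statement in this article which uses that result.

\begin{corollary}\label{cor:onerelator}
Let $G=\langle a,b\mid w\rangle$, where $w$ is not trivial, primitive or a proper power. If $G$ is hyperbolic, then $\rho^{(2)}(G)<0$.
\end{corollary}

\subsection{Summary of the article}

In Section \ref{sec:prelim} we express $L^2$-torsion as the determinant of $I-A$, where $A$ is the signed adjacency matrix of a directed graph which codes the suspension semiflow. The difficulty is that the terms of this determinant cancel.

In Section \ref{sec:horseshoe} we isolate a family of terms which do not cancel. For a virtually special hyperbolic group, we build a finite cover and a cohomology class whose average along closed orbits is largest exactly on a horseshoe that carries a free subgroup. The horseshoe therefore spans a face of Fried's polytope of homology directions \cite{Fr82}. The idea of studying faces of this polytope in finite covers is due to Liu \cite{Liu20}, who also used specialness, and to Hadari \cite{Ha20}. The new point is that the face can be prescribed, with half of the total entropy.

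In Section \ref{sec:eigenvalues} we use the fact that the Mahler measure of a polynomial is at least that of any of its faces \cite{Sm81}. On the horseshoe face the entries of $A$ become independent random phases, and this gives a lower bound proportional to the degree of the cover.

In Section \ref{sec:quotients} we show that every exponentially growing automorphism has a virtual hyperbolic quotient to which these results apply. Section \ref{sec:proofs} contains the proofs of the statements above.

\section{Preliminaries}\label{sec:prelim}

\subsection{Flow graphs}

Paths in directed graphs are always directed, and $\ell(\sigma)$ denotes the length of a path $\sigma$.

\begin{definition}
Let $G$ be a finitely generated group and let $\pi\colon G\to\Z$ be a homomorphism. A \emph{flow graph} for $G$ is a directed graph $\D$ on which $G$ acts freely with finite quotient, together with:
\begin{enumerate}
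\item $G$-invariant signs $\sgn(\alpha)=\pm1$ on the arrows;
\item an integer \emph{height} $\pi(x)$ for each vertex $x$, such that $\pi(gx)=\pi(g)+\pi(x)$ and each arrow raises the height by one.
\end{enumerate}
It is \emph{unambiguous} if there is at most one path from any vertex to any other. Its \emph{growth rate} is the spectral radius of the unsigned adjacency matrix of $G\backslash\D$. A \emph{flow line} is a bi-infinite path $\omega$, parametrised so that $\omega(t)$ has height $t$.
\end{definition}

The sign of a path is the product of the signs of its arrows. A flow graph for $G$ is also a flow graph, with the same growth rate, for every finite index subgroup. If $K\lhd G$ lies in $\ker\pi$, then $K\backslash\D$ is a flow graph for $G/K$.

Let $U\leqslant G$ have finite index and let $\zeta\colon U\to\mathbb{C}^\times$ be a character. Choose representatives for the $U$-orbits of vertices. Let $A_U(\zeta)$ be the matrix whose $(x,y)$-entry is the sum of $\sgn(\alpha)\zeta(g)$ over all $g\in U$ and all arrows $\alpha$ from $x$ to $gy$. It is well defined up to conjugacy, and we put $A_U=A_U(1)$. If $V\lhd U$ has finite abelian quotient, then
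\begin{equation}\label{eq:sum}
A_V\ \text{ is conjugate to }\ \bigoplus_{\zeta\in\Hom(U/V,S^1)}A_U(\zeta).
\end{equation}
A closed path $\sigma$ in $U\backslash\D$ determines a conjugacy class in $U$, so homomorphisms from $U$ to abelian groups may be evaluated on $\sigma$. Expanding the determinant gives
\begin{equation}\label{eq:cycles}
\det(I-\xi A_U(\zeta))=\sum_{\Sigma}\ \prod_{\sigma\in\Sigma}\bigl(-\sgn(\sigma)\,\zeta(\sigma)\,\xi^{\ell(\sigma)}\bigr),
\end{equation}
where $\Sigma$ runs over the families of pairwise disjoint simple closed paths in $U\backslash\D$.

Suppose that $\pi(U)\subset L\Z$. Let $\D^L$ be the graph whose vertices are the vertices of $\D$ with height in $L\Z$, and whose arrows are the paths of length $L$ between them. This is a flow graph for $U$, with heights $\pi/L$. If $A^{(L)}_U(\zeta)$ denotes its matrix, then
\begin{equation}\label{eq:power}
\det(I-\xi A_U(\zeta))=\det(I-\xi^LA^{(L)}_U(\zeta)).
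\end{equation}

\subsection{Determinants}

Integrals over compact groups are taken with respect to Haar probability measure. For a complex square matrix $B$ and $r>0$, put
\[
\m_r(B)=\sum_{\theta}\log^+\frac{|\theta|}{r}=\int_{S^1}\log\left|\det\left(I-\xi r^{-1}B\right)\right|d\xi ,
\]
where $\theta$ runs over the eigenvalues of $B$. The second equality is Jensen's formula. The function $\m_r$ is continuous and non-negative.

The signed adjacency operator $A$ of a flow graph is given by a matrix over $\Z G$. Writing $\tr_G$ for the von Neumann trace, consider
\[
\lim_{\varepsilon\to0}\tfrac12\tr_G\log\bigl((I-A)^*(I-A)+\varepsilon\bigr).
\]
If this limit is finite, then $I-A$ is injective and the limit is the logarithm of the Fuglede--Kadison determinant $\det_G(I-A)$. We need only the easy half of determinant approximation.

\begin{lemma}\label{lem:semicontinuity}
If $G$ is residually finite and $(U_j)$ is a cofinal chain, then $I-A$ is injective and
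\[
\log{\det}_G(I-A)\geqslant\limsup_{j\to\infty}\frac{\m_1(A_{U_j})}{[G:U_j]}\geqslant0 .
\]
\end{lemma}

\begin{proof}
For $\varepsilon>0$ and $\xi\in S^1$ we have
\[
\log|\det(I-\xi A_{U_j})|\leqslant\tfrac12\tr\log\bigl((I-\xi A_{U_j})^*(I-\xi A_{U_j})+\varepsilon\bigr).
\]
The matrices $A_{U_j}$ have uniformly bounded norm, and each non-trivial conjugacy class of $G$ misses $U_j$ for large $j$. By polynomial approximation, the right hand side divided by $[G:U_j]$ converges uniformly in $\xi$ to $\frac12\tr_G\log((I-\xi A)^*(I-\xi A)+\varepsilon)$. This limit does not depend on $\xi$. Indeed, multiplication by $x\mapsto\xi^{\pi(x)}$ conjugates $A$ and $\xi A$ into one another and preserves diagonal entries. Now integrate over $\xi$ and let $\varepsilon\to0$.
\end{proof}

\subsection{The flow graph of a mapping torus}

Let $f\colon\Gamma\to\Gamma$ be a cellular self-map of a finite connected graph which induces $\psi$ up to conjugation. Its mapping torus $X$ is a classifying space for $G=M(\psi)$. Orient the edges of $\Gamma$, and call their lifts to $\widetilde X$ \emph{horizontal}. Each $2$-cell of $\widetilde X$ has a horizontal edge $e$ as its bottom side and a lift of $f(e)$ as its top side.

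The vertices of the flow graph $\D_f$ are the horizontal edges. There is one arrow from $e$ to $e'$ for each occurrence of $e'$ in the top side above $e$, and its sign records the orientation of that occurrence. Thus the paths of length $n$ starting at $e$ correspond to the edges traversed by a lift of the untightened path $f^n(e)$, and they end at those edges. If $A$ is the signed adjacency operator of $\D_f$, then
\begin{equation}\label{eq:torsion}
-\rho^{(2)}(G)=\log{\det}_G(I-A).
\end{equation}
This standard computation appears in \cite{Cl17} for automorphisms, and it does not use surjectivity. The cellular chain complex of $\widetilde X$ is the mapping cone of $I-f_*$ on horizontal chains, so the sum formula \cite[Theorem 3.35]{Lu02} applies. The factor in degree zero reduces to a product of determinants of elements $1-g$ with $g$ of infinite order, so it is equal to $1$.

Now let $\psi$ be an automorphism, and let $U\leqslant G$ have finite index with $\pi(U)=d\Z$. By \eqref{eq:power}, $\det(I-\xi A_U)=\det(I-\xi^df_U)$, where $f_U$ is the action of a lift of $f^d$ on the $1$-chains of the cover of $\Gamma$ corresponding to $U\cap F$. The eigenvalues of $f_U$ are those of $\psi_U$, together with zeros and roots of unity coming from the action on vertices. Hence
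\begin{equation}\label{eq:monodromy}
\m_r(A_U)=\m_{r^d}(\psi_U)\qquad\text{for all } r\geqslant1 .
\end{equation}

\subsection{Special groups}

By \emph{virtually special} we mean virtually the fundamental group of a compact special cube complex. We use two facts.
\begin{enumerate}
\item A hyperbolic group acting properly and cocompactly on a CAT(0) cube complex is virtually special \cite{Ag13}.
\item If a hyperbolic group is the fundamental group of a compact special cube complex, then it is residually finite, and each quasi-convex subgroup is separable and is a retract of a finite index subgroup \cite{HW08}.
\end{enumerate}

\section{Horseshoes spanning a face}\label{sec:horseshoe}

This section is devoted to the following theorem.

\begin{theorem}\label{thm:face}
Let $G$ be a virtually special hyperbolic group and let $\D$ be an unambiguous flow graph for $G$ with growth rate $\lambda>1$. Let $1<\mu<\sqrt\lambda$. After adding a constant to the heights of the vertices, there are arbitrarily large integers $L$ for which there exist an integer $k\geqslant\mu^L$, a finite index subgroup $G'\leqslant G$ with $\pi(G')\subset L\Z$, a homomorphism $\chi\colon G'\to\Z$ and a non-empty subgraph $\cC\subset G'\backslash\D^L$ with the following properties.
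\begin{enumerate}
\item Every non-trivial closed path $\sigma$ in $G'\backslash\D^L$ satisfies $\chi(\sigma)\leqslant\ell(\sigma)$, with equality if and only if $\sigma$ lies in $\cC$.
\item Every vertex of $\cC$ has exactly $k$ incoming and $k$ outgoing arrows in $\cC$.
\item The fundamental group of each component of $\cC$ embeds in $G'$ as a retract of a finite index subgroup.
\end{enumerate}
\end{theorem}

After passing to a finite index subgroup, we may assume that $G$ is torsion-free and acts freely on a CAT(0) cube complex $Y$ with compact special quotient. Give $Y$ its CAT(0) metric $d$, which is Gromov hyperbolic. Fix an equivariant map from the vertex set of $\D$ to $Y$, and identify vertices with their images when discussing distances and halfspaces.

There is a constant $\kappa_0\geqslant1$ such that the ends of each arrow are at distance at most $\kappa_0$, and such that $|\pi(x)-\pi(y)|\leqslant\kappa_0d(x,y)+\kappa_0$ for all vertices $x,y$. Paths in $\D$ are therefore uniform quasi-geodesics. By the Morse lemma and the bound on heights, there is a constant $D$ such that any two flow lines $\omega,\omega'$ at finite Hausdorff distance satisfy $d(\omega(t),\omega'(t))\leqslant D$ for all $t$.

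Choose a vertex $x_0$ lying over a strongly connected component of $G\backslash\D$ with spectral radius $\lambda$, and normalise the heights so that $\pi(x_0)=0$. A \emph{loop} is a non-trivial path from $x_0$ to a vertex $ax_0$ with $a\in G$, and $a$ is its \emph{label}. Loops can be concatenated, and the labels then multiply. By unambiguity a loop is determined by its label. For each $\lambda'<\lambda$ there are infinitely many $n$ such that at least $(\lambda')^n$ loops have length $n$.

\subsection{Parallel flow lines}

Cohomology classes cannot distinguish flow lines at finite Hausdorff distance, so we first control these. The argument is a standard one in the theory of unambiguous monoids of relations; see \cite[Chapter 9]{BPR10}.

\begin{lemma}\label{lem:parallel}
There are a loop $\gamma_0$ and a non-empty finite set $S$ of vertices of height $0$, all within distance $D$ of $x_0$, with the following properties.
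\begin{enumerate}
\item If $w=\gamma_0\alpha\gamma_0$ is a loop with label $u$, where $\alpha$ is a loop, then there is a permutation $P_w$ of $S$ such that each $s\in S$ is joined by a path to $uP_w(s)$.
\item Let $\omega'$ be a bi-infinite concatenation of translates $g_jw_j$ of such loops. Then every flow line at finite Hausdorff distance from $\omega'$ passes through vertices $g_js_j$, where $s_j\in S$ and $s_{j+1}=P_{w_j}(s_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the finite set of vertices of height $0$ within distance $D$ of $x_0$. For a loop $\alpha$ with label $a$ and for $y,y'\in\mathcal B$, let $J_\alpha(y,y')$ be the number of paths from $y$ to $ay'$ which are within $D$ of $\alpha$ at every height. Then $J_{\alpha\beta}=J_\alpha J_\beta$. All entries are $0$ or $1$, so these matrices form a finite semigroup $\mathcal M$. The minimal ideal of $\mathcal M$ contains an idempotent $E$, and $E\mathcal ME$ is a group with identity $E$. Choose $\gamma_0$ with $J_{\gamma_0}=E$, and let $S=\{s\mid E(s,s)=1\}$. Note that $x_0\in S$.

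Since $E^2=E$, whenever $E(y,y')=1$ there is exactly one $s$ with $E(y,s)=E(s,y')=1$. This $s$ lies in $S$. To see this, choose $s'$ with $E(y,s')=E(s',s)=1$. Then $E(s',y')=1$, so $s'=s$ by uniqueness. Uniqueness also shows that the restriction of $E$ to $S\times S$ is the identity matrix.

It follows that if $J,J'\in E\mathcal ME$ and $J(y,s)=J'(s,y')=1$, then $s\in S$. Hence restriction to $S\times S$ is a homomorphism on the group $E\mathcal ME$. Its values are non-negative integer matrices with non-negative integer inverses, so they are permutation matrices. Let $P_w$ be the permutation given by $J_w$. This proves (1).

A flow line as in (2) is within $D$ of $\omega'$ at every height. It therefore passes through vertices $g_js_j$ with $s_j\in\mathcal B$ and $J_{w_j}(s_j,s_{j+1})=1$ for all $j$. By the previous paragraph each $s_j$ lies in $S$.
\end{proof}

\subsection{Necks}

Let $c_0$ be the label of $\gamma_0$. It has infinite order, so it skewers a hyperplane of $Y$; see \cite[Section 2]{CS11}. After replacing $\gamma_0$ by a power, which does not affect Lemma \ref{lem:parallel}, there is thus a hyperplane $h$ with closed halfspaces $\h^+,\h^-$ such that $c_0\h^+\subset\h^+-h$. Fix a point $o\in h$. Both $d(c_0^nx_0,\h^-)$ and $d(c_0^{-n}x_0,\h^+)$ tend to infinity with $n$.

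\begin{lemma}\label{lem:guide}
There is a constant $\kappa\geqslant\max\{D,d(o,x_0)\}$ such that the following holds for all sufficiently large $N$. Let $\tau$ be a translate of a loop which begins and ends with $\gamma_0^N$, and suppose that $\tau$ runs from $gx_0$ to $g'x_0$. Let $y\in g\h^-$ and $z\in g'\h^+$.
\begin{enumerate}
\item Every vertex of $\tau$ lies within $\kappa$ of the geodesic $[y,z]$.
\item If $y=\omega(t)$ and $z=\omega(t')$ for a flow line $\omega$, then each vertex $v$ of $\tau$ satisfies $d(v,\omega(\pi(v)))\leqslant\kappa$ and $\pi(v)\geqslant\min\{t,t'\}-\kappa$.
\item If $\tau'$ is a second such path, from $gx_0$ to $g''x_0$, and $g'\h^+$ meets $g''\h^+$, then vertices of $\tau$ and $\tau'$ of equal height are within $\kappa$ of each other. The symmetric statement holds for two paths with the same terminal vertex.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $g=1$. All bounds below are independent of $N$ and $\tau$. The halfspace $\h^-$ is convex and $d(c_0^nx_0,\h^-)\to\infty$, so the Gromov products $(y\mid c_0^nx_0)_{x_0}$ are bounded for $y\in\h^-$ and $n\geqslant0$. Since $\tau$ is a uniform quasi-geodesic through $c_0^Nx_0$, the product $(c_0^Nx_0\mid g'x_0)_{x_0}$ is large when $N$ is large. By hyperbolicity, $(y\mid g'x_0)_{x_0}$ is bounded. In the same way $(x_0\mid z)_{g'x_0}$ is bounded. As $d(x_0,g'x_0)$ is large, the segment $[x_0,g'x_0]$ lies in a bounded neighbourhood of $[y,z]$. The Morse lemma now gives (1).

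In (2), the Morse lemma shows that $v$ is boundedly close to $\omega(t'')$ for some $t''$ between $t$ and $t'$. Then $|t''-\pi(v)|$ is bounded, and both assertions follow.

For (3), choose $z$ in the intersection and take $y=o$. By (1), both paths lie in a bounded neighbourhood of $[x_0,z]$. Given a vertex of each, the one which lies earlier along this geodesic is boundedly close to a vertex of the other path. If the two given vertices have equal heights, the bound on heights shows that they are boundedly close. It remains to take $\kappa$ larger than all these bounds.
\end{proof}

Fix $N>\kappa$ large enough for Lemma \ref{lem:guide} and for the following conditions, and put $\gamma=\gamma_0^N$ and $c=c_0^N$.
\begin{enumerate}
\item[(a)] Fewer than $N$ elements of $G$ move $x_0$ by at most $\kappa$.
\item[(b)] Vertices whose heights differ by at least $N$ are more than $10\kappa$ apart.
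\item[(c)] The halfspaces $c^{-1}\h^-$ and $c\h^+$ are at distance more than $10\kappa$ from $x_0$.
\end{enumerate}
The \emph{neck} at $q\in G$ is the pair of disjoint halfspaces $qc^{-1}\h^-$ and $qc\h^+$. These are its \emph{sides}, and $qx_0$ is its \emph{centre}. A neck \emph{separates} two sets if they are contained in opposite sides. By Lemma \ref{lem:guide}, applied to a translate of $\gamma^2$, a geodesic which meets both sides of a neck passes within $\kappa$ of the centre. A flow line which meets both sides does so at time $\pi(q)$.

\subsection{A ping-pong subgroup}

Since $\mu^2<\lambda$, there are arbitrarily large $n$ for which we can choose distinct loops $\alpha_1,\dots,\alpha_k$ of length $n$ with $k\geqslant\mu^L$, where $L=2n+8\ell(\gamma)$. Let $a_i$ be the label of $\alpha_i$, and put
\[
w_i=(\gamma^2\alpha_i\gamma^2)^2,\qquad b_i=c^2a_ic^2,\qquad u_i=b_i^2 .
\]
The loop $w_i$ has length $L$ and label $u_i$, and $\pi(b_i)=L/2$.

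Put $R=3\kappa_0L+10\kappa$. By residual finiteness, the stabiliser of $\h^+$ has a finite index subgroup $H$ such that $\pi(H)\subset L\Z$ and every non-trivial element of $H$ moves $x_0$ by more than $R$. Let
\[
Q=\langle u_1,\dots,u_k\rangle,\qquad Q^+=\langle H,Q\rangle .
\]
We identify the signs $e=\pm$ with $\pm1$, and define halfspaces $\fu_i^e=b_i^ec^{-e}\h^e$.

\begin{lemma}\label{lem:disjoint}
The halfspace $\fu_i^e$ is disjoint from $\h^{-e}$. The halfspaces $\eta\fu_i^e$, for distinct triples $(\eta,i,e)$ with $\eta\in H$, are pairwise disjoint.
\end{lemma}

\begin{proof}
We give the argument for $e=+$, the other case being symmetric. The loop $\tau_i=\gamma^2\alpha_i\gamma$ runs from $x_0$ to $b_ic^{-1}x_0$. If there were a point $y\in\h^-\cap\fu_i^+$, then Lemma \ref{lem:guide}(1) with $z=y$ would place both ends of $\tau_i$ within $\kappa$ of $y$, contrary to (b). This proves the first assertion. It also shows that halfspaces $\eta\fu_i^e$ with opposite signs are disjoint.

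Suppose that $z\in\fu_i^+\cap\eta\fu_j^+$. Since $o,\eta o\in h$, Lemma \ref{lem:guide}(1) shows that $[\eta o,z]$ passes within $2\kappa$ of $o$ and that $[o,z]$ passes within $2\kappa$ of $\eta o$. Thus
\[
d(\eta o,z)\geqslant d(\eta o,o)+d(o,z)-4\kappa,\qquad d(o,z)\geqslant d(o,\eta o)+d(\eta o,z)-4\kappa .
\]
Adding these gives $d(o,\eta o)\leqslant4\kappa$, so $\eta=1$.

Let $g=(b_ic^{-1})^{-1}b_jc^{-1}$. Applying Lemma \ref{lem:guide}(3) to the final copies of $\gamma$ in $\tau_i$ and $\tau_j$, we see that $c_0^pgc_0^{-p}$ moves $x_0$ by at most $\kappa$ for $0\leqslant p\leqslant N$. By (a), $g$ commutes with a non-trivial power of $c_0$. The centraliser of this power is cyclic, and $\pi$ is injective on it because $\pi(c_0)\neq0$. Since $\pi(g)=0$, we get $g=1$. Hence $a_i=a_j$ and $i=j$.
\end{proof}

The next lemma is a ping-pong argument in the style of \cite{Gi99}. A word
\begin{equation}\label{eq:word}
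g=\eta_0u_{i_1}^{e_1}\eta_1\cdots u_{i_p}^{e_p}\eta_p,\qquad p\geqslant1,\quad\eta_j\in H,
\end{equation}
is \emph{reduced} if there is no $1\leqslant j<p$ with $\eta_j=1$, $i_j=i_{j+1}$ and $e_j=-e_{j+1}$. For $1\leqslant j\leqslant p$, put $v_j=\eta_0u_{i_1}^{e_1}\cdots u_{i_{j-1}}^{e_{j-1}}\eta_{j-1}$ and $q_j=v_jb_{i_j}^{e_j}$. Note that $\pi(q_j)\in L/2+L\Z$.

\begin{lemma}\label{lem:pingpong}
If \eqref{eq:word} is reduced, then each of the necks at $q_1,\dots,q_p$ separates $\h^{-e_1}$ from $g\h^{e_p}$. If $p\geqslant2$, then $d(q_1x_0,q_2x_0)>10\kappa$. Moreover, $Q$ is free on the $u_i$, we have $Q^+=H*Q$, and $Q^+$ is quasi-convex.
\end{lemma}

\begin{proof}
Directly from the definitions, the neck at $b_i^e$ separates $Y-\fu_i^e$ from $u_i^e(Y-\fu_i^{-e})$. In particular, $u_i^e(Y-\fu_i^{-e})\subset\fu_i^e$. Using Lemma \ref{lem:disjoint}, and inducting along the prefix and along the suffix of the word, we obtain
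\[
v_j^{-1}\h^{-e_1}\subset Y-\fu_{i_j}^{e_j},\qquad\eta_ju_{i_{j+1}}^{e_{j+1}}\cdots u_{i_p}^{e_p}\eta_p\,\h^{e_p}\subset Y-\fu_{i_j}^{-e_j}.
\]
This proves the first assertion. By (c), $\eta_1b_{i_2}^{e_2}x_0$ lies in $\eta_1\fu_{i_2}^{e_2}$, which is disjoint from $\fu_{i_1}^{-e_1}$. So $q_2x_0$ lies in a side of the neck at $q_1$, and the second assertion follows from (c).

Since $gh$ is disjoint from $h$, no reduced word represents an element of $H$. This gives the free product decomposition.

The geodesic $[o,go]$ passes within $\kappa$ of every centre $q_jx_0$. Any two consecutive points of the sequence $o,q_1x_0,\dots,q_px_0,go$ lie within a bounded distance of a common $Q^+$-translate of $h$. Hyperplanes are convex, so $[o,go]$ lies in a bounded neighbourhood of $Q^+h$. As $H$ acts cocompactly on $h$, the subgroup $Q^+$ is quasi-convex.
\end{proof}

The set of $g\in G$ with $d(h,gh)\leqslant R$ is a finite union of double cosets $HgH$. Since $Q^+$ is separable and a virtual retract, there is a finite index subgroup $G'\leqslant G$ which contains $Q^+$, retracts onto $Q^+$, has $\pi(G')\subset L\Z$, and satisfies
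\begin{equation}\label{eq:collar}
g\in G',\quad d(h,gh)\leqslant R\quad\Longrightarrow\quad g\in Q^+ .
\end{equation}
In particular $G'$ retracts onto $Q$.

If $g\in Q^+-H$, then a neck separates $o$ from $go$. So $d(o,go)>9\kappa$ by (c), and hence $d(x_0,gx_0)>7\kappa$. Together with \eqref{eq:collar} and the choice of $H$, this shows that
\begin{equation}\label{eq:short}
\text{no non-trivial element of $G'$ moves $x_0$ by at most $2D$.}
\end{equation}

\subsection{Counting crossings}

Call the $G'$-translates of $h$ \emph{walls}. By \eqref{eq:collar} and Lemma \ref{lem:pingpong}, distinct walls are disjoint and the stabiliser of $h$ in $G'$ is $H$. Each wall $W=gh$ thus has well defined halfspaces $W^\pm=g\h^\pm$. The walls are the edges of a tree $T$ on which $G'$ acts, and we orient $W$ from $W^-$ to $W^+$. Let $\chi(g)$ be the signed number of edges in the path from a vertex $x$ of $T$ to $gx$. This defines a homomorphism $\chi\colon G'\to\Z$.

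\begin{lemma}\label{lem:chi}
We have $\chi(u_i)=1$ for each $i$.
\end{lemma}

\begin{proof}
The edges $h$ and $u_ih$ of $T$ are distinct and coherently oriented, because $u_i\h^+$ is disjoint from $\h^-$. It suffices to show that no wall $gh$ separates them. Such a wall would be within distance $R$ of $h$, so $g\in Q^+-(H\cup u_iH)$. The reduced words for $g$ and $u_i^{-1}g$ then have the same final exponent $e$. By Lemma \ref{lem:pingpong}, the halfspace $g\h^e$ is disjoint from both $h$ and $u_ih$. So $gh$ does not separate them.
\end{proof}

\begin{proposition}\label{prop:count}
Let $g\in G'$ and $m\geqslant1$, and let $\omega$ be a flow line with $g\omega(t)=\omega(t+mL)$ for all $t$. Then $\chi(g)\leqslant m$. If equality holds, then $\omega$ is at finite Hausdorff distance from a bi-infinite concatenation of translates $g_jw_{i_j}$ with $g_j\in G'$.
\end{proposition}

\begin{proof}
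We may assume that $\chi(g)>0$, so that $g$ has an axis in $T$. List in order the edges $W_j$, $j\in\Z$, of the axis which point in the direction of translation. Then $gW_j=W_{j+m'}$ for some $m'\geqslant\chi(g)$, and $W_{j+1}^+\subset W_j^+$. For each $j$, the vertex $\omega(t)$ lies in $W_j^-$ when $t\ll0$ and in $W_j^+$ when $t\gg0$. The regions
\[
Z_j=Y-(W_j^-\cup W_{j+1}^+)
\]
are pairwise disjoint. Call $t$ a \emph{middle time} if $t\in L/2+L\Z$.

We claim that each $Z_j$ contains $\omega(t)$ for some middle time $t$. We also claim that if there is only one such time $t_j$, then there are $g_j\in G'$ and an index $i_j$ with
\[
W_j=g_jh,\qquad W_{j+1}=g_ju_{i_j}h,\qquad t_j=\pi(g_jb_{i_j}),\qquad d(\omega(t_j),g_jb_{i_j}x_0)\leqslant\kappa .
\]

Suppose first that $d(W_j,W_{j+1})>R$. Then $\omega$ has at least $2L$ consecutive vertices in $Z_j$, so there are at least two such middle times.

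Otherwise, by \eqref{eq:collar} we may write $W_j=g'h$ and $W_{j+1}=g'g''h$, where $g'\in G'$ and $g''$ is a reduced word \eqref{eq:word}. The halfspaces $\h^-$ and $g''\h^+$ are disjoint, and only one pair of halfspaces bounded by $h$ and $g''h$ can be disjoint. So $e_1=e_p=+$ by Lemma \ref{lem:pingpong}. Each of the necks at $g'q_1,\dots,g'q_p$ therefore separates $W_j^-$ from $W_{j+1}^+$. At the middle time $\pi(g'q_i)$, the flow line $\omega$ is within $\kappa$ of the centre $g'q_ix_0$, and so it lies in $Z_j$ by (c). If $p\geqslant2$, then the first two centres are more than $10\kappa$ apart, so the corresponding times are distinct. If $p=1$, take $g_j=g'\eta_0$. This proves both claims.

A period of $\omega$ contains exactly $m$ middle times. Hence $\chi(g)\leqslant m'\leqslant m$.

Now suppose that $\chi(g)=m$. Then each $Z_j$ accounts for exactly one middle time $t_j$, and $t_{j+m}=t_j+mL$. We have $\omega(t_j)\in W_{j+1}^-$, and the neck at $g_{j+1}b_{i_{j+1}}$ separates $W_{j+1}^-$ from $W_{j+2}^+$. Lemma \ref{lem:guide}(2) gives $t_{j+1}\geqslant t_j-\kappa$. As these are distinct middle times and $L>\kappa$, the sequence $(t_j)$ is increasing. It follows that $t_{j+1}=t_j+L$ for all $j$.

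Since $g_{j+1}h=g_ju_{i_j}h$, we have $g_{j+1}=g_ju_{i_j}\eta$ for some $\eta\in H$. The centres $g_jb_{i_j}x_0$ and $g_{j+1}b_{i_{j+1}}x_0$ are at distance at most $\kappa_0L+2\kappa$. They are within $\kappa_0L/2$ of $g_ju_{i_j}x_0$ and $g_{j+1}x_0$ respectively. So $\eta$ moves $x_0$ by at most $2\kappa_0L+2\kappa\leqslant R$, and hence $\eta=1$. The paths $g_jw_{i_j}$ therefore concatenate to a flow line, which is within $\kappa$ of $\omega$ at every middle time.
\end{proof}

\subsection{Proof of Theorem \ref{thm:face}}

Let $P_i=P_{w_i}$ be the permutations given by Lemma \ref{lem:parallel}. Let $\cC\subset G'\backslash\D^L$ be the image of the paths from $s$ to $u_iP_i(s)$, for $s\in S$ and $1\leqslant i\leqslant k$. By \eqref{eq:short}, the vertices of $S$ lie in distinct $G'$-orbits. As the $u_i$ are distinct, these $k|S|$ paths give distinct arrows. Thus $\cC$ is a finite cover of the rose with petals $u_1,\dots,u_k$, which proves (2). The fundamental group of each component is identified with a finite index subgroup of the retract $Q$, which proves (3).

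A closed path of length $m$ in $\cC$ represents a positive word of length $m$ in the $u_i$, so it has $\chi=m$ by Lemma \ref{lem:chi}. Any closed path of length $m$ in $G'\backslash\D^L$ lifts to a flow line as in Proposition \ref{prop:count}, so it has $\chi\leqslant m$. In the case of equality it lies in $\cC$, by Proposition \ref{prop:count}, Lemma \ref{lem:parallel}(2) and unambiguity. This proves (1). \qed

\subsection{Special reductions}

We shall apply Theorem \ref{thm:face} to quotients.

\begin{definition}
A flow graph $\D$ for $G$ has a \emph{special reduction} if there are a finite index subgroup $G_1\leqslant G$ and a subgroup $K\lhd G_1$ with $K\leqslant\ker\pi$, such that $G_1/K$ is hyperbolic and virtually special and $K\backslash\D$ is unambiguous.
\end{definition}

\begin{corollary}\label{cor:face}
Let $\D$ be a flow graph for a finitely generated group $G$, with growth rate $\lambda>1$ and with a special reduction. Then the conclusion of Theorem \ref{thm:face} holds, with \textup{(3)} replaced by:
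\begin{enumerate}
\item[\textup{(3$'$)}] The fundamental group of some component $\cC_0$ of $\cC$ embeds in $G'$ as a retract $Q_0$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:face} to $K\backslash\D$ and pull the subgroup and the homomorphism back to $G_1$. The finite quotient graph does not change. For any component $\cC_0$, the map $\pi_1(\cC_0)\to G_1$ is injective, and its image $Q_0$ maps isomorphically to a virtual retract of $G_1/K$. So $Q_0$ is a retract of a finite index subgroup of $G'$. Replace $G'$ by this subgroup and $\cC$ by its preimage. Properties (1) and (2) persist, and $\cC_0$ lifts isomorphically.
\end{proof}

\section{Eigenvalues in finite covers}\label{sec:eigenvalues}

We begin with an estimate for determinants with independent phases. The proof follows Barvinok's method for approximating permanents \cite{Ba99}.

\begin{lemma}\label{lem:random}
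There is an absolute constant $C$ with the following property. Take a finite directed graph with $n$ vertices, each with $k\geqslant1$ incoming and $k$ outgoing arrows. Weight the arrows by independent uniformly distributed elements of $S^1$, and let $B$ be the weighted adjacency matrix. Then
\[
\mathbb E\log|\det B|\geqslant n\left(\tfrac12\log k-C\right).
\]
\end{lemma}

\begin{proof}
Ullrich \cite{Ul88} proved that there is an absolute constant $C_0$ such that
\[
\mathbb E\log\Bigl|\sum_j z_jv_j\Bigr|\geqslant\tfrac12\log\sum_j|v_j|^2-C_0
\]
for complex numbers $v_j$ and independent uniform $z_j\in S^1$. The same inequality holds for vectors $v_j$ in a Hilbert space. Indeed, diagonalising the Gram matrix writes $\|\sum z_jv_j\|^2/\sum\|v_j\|^2$ as a convex combination of terms $|\langle z,y\rangle|^2$ with $y$ a unit vector, and the logarithm is concave.

Let $N_i$ be the $L^2$-norm of $\det B$ as a function of the weights in the last $n-i$ rows. It depends on the weights in the first $i$ rows. Since $\det B$ is linear in the weights of row $i$, averaging over that row gives $\mathbb E\log N_i\geqslant\mathbb E\log N_{i-1}-C_0$. Hence $\mathbb E\log|\det B|\geqslant\log N_0-C_0n$.

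Distinct monomials in the weights are orthonormal, so $N_0^2$ is the permanent of the unweighted adjacency matrix. By the van der Waerden inequality \cite{Eg81}, this permanent is at least $k^nn!/n^n\geqslant(k/e)^n$. We may take $C=C_0+1/2$.
\end{proof}

\begin{theorem}\label{thm:spectrum}
Let $\D$ be a flow graph for a finitely generated group $G$, with growth rate $\lambda>1$ and with a special reduction.
\begin{enumerate}
\item For each $1\leqslant r<\lambda^{1/2}$, there is a finite index subgroup $U\leqslant G$ such that $A_U$ has an eigenvalue of modulus greater than $r$.
\item For each $1\leqslant r<\lambda^{1/4}$, there is a finite index subgroup $G'\leqslant G$ such that every finite index subgroup of $G$ contains a finite index subgroup $U\lhd G'$ with $\m_r(A_U)\geqslant\frac12[G':U]$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $L,k,G',\chi,\cC,\cC_0$ and $Q_0$ from Corollary \ref{cor:face}, for a value of $\mu$ specified below. Put $\phi=\pi/L-\chi\colon G'\to\Z$. For $z\in\mathbb C^\times$, let $z^\phi$ denote the character $g\mapsto z^{\phi(g)}$.

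Let $V\leqslant G'$ have finite index and let $\zeta\colon V\to S^1$ be a character. Let $B_V(\zeta)$ be the matrix defined like $A_V^{(L)}(\zeta)$, but using only the preimage of $\cC$ in $V\backslash\D^L$. The class $\phi$ is non-negative on closed paths of $V\backslash\D^L$, and it vanishes exactly on those in this preimage. By \eqref{eq:cycles} and \eqref{eq:power}, the function
\[
z\mapsto\det\bigl(I-\xi r^{-1}A_V(\zeta z^\phi)\bigr)
\]
is a polynomial with constant term $\det(I-\xi^Lr^{-L}B_V(\zeta))$. Applying Jensen's inequality in $z$ and then integrating over $\xi\in S^1$, we obtain
\begin{equation}\label{eq:face}
\int_{S^1}\m_r\bigl(A_V(\zeta z^\phi)\bigr)\,dz\geqslant\m_{r^L}(B_V(\zeta)).
\end{equation}

For (1), choose $\mu$ with $r<\mu<\sqrt\lambda$ and take $V=G'$. The signs on $\cC_0$ define a character $Q_0\to\{\pm1\}$. It extends over $G'$ to a character $\zeta$ by means of the retraction. The block of $B_V(\zeta)$ corresponding to $\cC_0$ is then conjugate to the unsigned adjacency matrix of $\cC_0$, which has the eigenvalue $k>r^L$. By \eqref{eq:face} and continuity, there is a root of unity $z$ such that $A_V(\zeta z^\phi)$ has an eigenvalue of modulus greater than $r$. By \eqref{eq:sum}, we may take $U=\ker(\zeta z^\phi)$.

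For (2), choose $\mu$ with $r^2<\mu<\sqrt\lambda$, and choose $L$ so large that
\[
\tfrac12\log k-C-L\log r\geqslant1 .
\]
Let $V$ be the intersection of the kernels of all homomorphisms from $G'$ to groups of order at most $j$. This subgroup has finite index, and for large $j$ it lies in any given finite index subgroup of $G$. It is preserved by every endomorphism of $G'$, and in particular by the retraction onto $Q_0$. Hence $V\cap Q_0$ is a retract of $V$, and so are its conjugates in $G'$.

Let $\mathbb T$ be the identity component of $\Hom(V,S^1)$, and let $\cC'$ be a component of the preimage of $\cC_0$ in $V\backslash\D^L$. Its fundamental group is one of these retracts, so the restriction map $\mathbb T\to H^1(\cC';S^1)$ is surjective. Thus, for a Haar random $\zeta\in\mathbb T$, the spectrum of the block $B'(\zeta)$ of $B_V(\zeta)$ corresponding to $\cC'$ is distributed as if the arrows had independent uniform weights. If $\cC'$ has $n$ vertices, then Lemma \ref{lem:random} gives
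\[
\int_{\mathbb T}\m_{r^L}(B'(\zeta))\,d\zeta\geqslant\int_{\mathbb T}\log|\det B'(\zeta)|\,d\zeta-nL\log r\geqslant n .
\]
The preimage of $\cC_0$ has at least $[G':V]$ vertices, and all other blocks contribute non-negatively. Since $z^\phi\in\mathbb T$ for $z\in S^1$, integrating \eqref{eq:face} over $\mathbb T$ yields
\[
\int_{\mathbb T}\m_r(A_V(\zeta))\,d\zeta\geqslant[G':V].
\]

Let $U$ be the intersection of the kernels of the characters in $\mathbb T$ of order dividing $p$. It is characteristic in $V$, so it is normal in $G'$. By \eqref{eq:sum}, $\m_r(A_U)/[V:U]$ is the average of $\m_r(A_V(\zeta))$ over these characters. The integrand is continuous, so this average converges to the integral as $p\to\infty$. For large $p$ we get $\m_r(A_U)\geqslant\frac12[G':U]$.
\end{proof}

\section{Hyperbolic quotients of mapping tori}\label{sec:quotients}

Let $\psi$ be an automorphism with stretch factor $\lambda>1$ and let $G=M(\psi)$. Represent $\psi$ by a relative train track map $f\colon\Gamma\to\Gamma$ \cite[Section 5]{BH92}. There is an exponentially growing stratum $\cH$ whose transition matrix is irreducible with spectral radius $\lambda$. Let $\Lambda$ be the union of the lower strata, so that $\Lambda$ and $\Lambda\cup\cH$ are $f$-invariant. We use two properties of relative train tracks. If $e$ is an edge of $\cH$, then $f(e)$ begins and ends with edges of $\cH$. Moreover, tightening $f^n(e)$ never cancels an edge of $\cH$.

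Let $\D_\cH\subset\D_f$ be the full subgraph spanned by the lifts of the edges of $\cH$. It is a flow graph with growth rate $\lambda$.

\begin{proposition}\label{prop:reduction}
The flow graph $\D_\cH$ has a special reduction.
\end{proposition}

We first remove the lower strata, and then perform a Dehn filling along the polynomially growing subgroups of what remains.

\subsection{Collapsing the lower strata}

Let $F_1\leqslant F$ be a characteristic finite index subgroup and let $\Gamma_1\to\Gamma$ be the corresponding cover. The map $f$ lifts to a homotopy equivalence $f_1$ of $\Gamma_1$, whose mapping torus has fundamental group $G_1$ of finite index in $G$.

Collapse each component of the preimage of $\Lambda$ in $\Gamma_1$ to a point. We obtain a graph $\Delta$ and an induced cellular map $\bar f\colon\Delta\to\Delta$. The map $\bar f$ is surjective on the free group $F_\Delta=\pi_1(\Delta)$, so it is a homotopy equivalence. The fundamental group $G_\Delta=F_\Delta\rtimes\Z$ of its mapping torus is a quotient $G_1/K_1$ with $K_1\leqslant\ker\pi$. The preimage of $\cH$ becomes an $\bar f$-invariant subgraph $\Delta_0\subset\Delta$, and $K_1\backslash\D_\cH$ is the full subgraph of $\D_{\bar f}$ spanned by the lifts of the edges of $\Delta_0$.

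\begin{lemma}\label{lem:collapse}
We may choose $F_1$ so that the path $\bar f^n(e)$ is immersed for every edge $e$ of $\Delta_0$ and every $n\geqslant1$.
\end{lemma}

\begin{proof}
A \emph{junction} is a subpath $\overline{e}_1\sigma e_2$ of an untightened path $f^n(e)$, where $e,e_1,e_2$ are oriented edges of $\cH$ and $\sigma$ is a possibly trivial path in $\Lambda$. Its \emph{image} is the junction $\overline{e}'_1f(\sigma)e'_2$, where $e_i'$ is the first edge of $f(e_i)$. Every junction is an iterated image of one of the finitely many junctions in the paths $f(e)$.

A lift of a junction to $\Gamma_1$ becomes a backtrack in $\Delta$ exactly when $e_1=e_2$ and the closed path $\sigma$ represents a conjugacy class in $F_1$. If $e_1=e_2$, then $\sigma$ is not null-homotopic, because edges of $\cH$ do not cancel.

For each of the finitely many initial junctions, consider the first iterated image with $e_1=e_2$, if there is one. Choose $F_1$ to avoid the finitely many non-trivial conjugacy classes obtained in this way. The later images give the images of these classes under powers of $\psi$. They also avoid $F_1$, since $F_1$ is characteristic.
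\end{proof}

Fix such a choice. Call a path in $\Delta_0$ \emph{legal} if all its iterates under $\bar f$ are immersed. Some power $\bar f^p$ at least doubles the length of every legal path.

\subsection{Filling the polynomially growing subgroups}

Let $\mathcal P$ be the set of non-trivial maximal polynomially growing subgroups of $F_\Delta$ for $\bar f$. The conjugacy class of each of their elements grows polynomially. By Levitt \cite{Lev09}, these subgroups are finitely generated, fall into finitely many conjugacy classes and form a malnormal family. By Dahmani--Li \cite[Theorem 4]{DL22}, the group $G_\Delta$ is hyperbolic relative to their suspensions $P\rtimes\Z$; see also \cite{Gh23}. For $P\in\mathcal P$, let $T_P\subset\widetilde\Delta$ be the minimal $P$-invariant subtree.

\begin{lemma}\label{lem:overlap}
There is a constant $\ell_0$ such that no legal path of length at least $\ell_0$ lifts to a subtree $T_P$.
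\end{lemma}

\begin{proof}
Every segment of $T_P$ lies in the axis of an element of $P$. Let $C'\geqslant1$ be a bounded cancellation constant for $\bar f^p$ \cite{Co87}. Suppose that the axis of $a\in P$ contains a legal segment of length $l\geqslant4C'$. Then the axis of its image under $\bar f^p$ contains a legal segment of length at least $2l-2C'\geqslant3l/2$. Iterating, we obtain legal segments of exponentially growing length.

If one of these segments is longer than the corresponding translation length, then that axis is entirely legal, and the conjugacy class of $a$ grows exponentially. If none is, then the translation lengths grow exponentially anyway. Both cases contradict $a\in P$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reduction}]
For $P\in\mathcal P$, let $N_P$ be the intersection of all subgroups of $P$ of index at most $j$, where $j$ is large. The subgroup $K_2=\langle N_P\mid P\in\mathcal P\rangle$ is normal in $G_\Delta$, and
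\[
G_\Delta/K_2=(F_\Delta/K_2)\rtimes\Z .
\]
Osin's Dehn filling theorem \cite{Os07} states that, if the filling kernels avoid a certain finite set of non-trivial elements, then the quotient is hyperbolic relative to the quotients of the peripheral subgroups. So $G_\Delta/K_2$ is hyperbolic relative to the virtually cyclic groups $(P/N_P)\rtimes\Z$, and is therefore hyperbolic. The same theorem, applied to $F_\Delta$ and the malnormal family $\mathcal P$, shows that $F_\Delta/K_2$ is hyperbolic.

Dahmani--Krishna--Mutanguha \cite{DKM25} proved that if both $N$ and $N\rtimes\Z$ are hyperbolic, possibly with torsion, then $N\rtimes\Z$ acts properly and cocompactly on a CAT(0) cube complex. Hence $G_\Delta/K_2$ is virtually special.

It remains to prove unambiguity. By malnormality, distinct subtrees $T_P$ have overlaps of bounded length. The girths of the graphs $N_P\backslash T_P$ tend to infinity with $j$. So for large $j$ these graphs have girth more than $2\ell_0$ and form a graphical $C'(1/6)$ presentation of $F_\Delta/K_2$ over $\Delta$; see \cite{Gr15}. By Greendlinger's lemma, a non-trivial geodesic in $\widetilde\Delta$ whose ends lie in the same $K_2$-orbit has a subsegment in some $T_P$ of length more than half the least girth. By Lemma \ref{lem:overlap}, such a geodesic is not the lift of a legal path.

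It now follows from Lemma \ref{lem:collapse} that, for each edge $e$ of $\Delta_0$, the edges traversed by a lift of $\bar f^n(e)$ lie in distinct $K_2$-orbits. Let $K$ be the kernel of $G_1\to G_\Delta/K_2$. We have shown that distinct paths in $K\backslash\D_\cH$ with the same initial vertex have distinct terminal vertices, as required.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:eigenvalues}}

We keep the notation of Section \ref{sec:quotients}. For each finite index subgroup $U\leqslant G$, the matrix $A_U$ of $\D_f$ is block triangular, and the matrix of $\D_\cH$ is a diagonal block. By Proposition \ref{prop:reduction}, the conclusions of Theorem \ref{thm:spectrum} hold for $\D_\cH$, and hence also for $\D_f$. Part (1) now follows from \eqref{eq:monodromy}.

For (2) we may assume that $r\geqslant1$. Theorem \ref{thm:spectrum}(2) gives a constant $\delta'>0$ and a cofinal chain $(U_j)$ such that, if $\pi(U_j)=d_j\Z$, then
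\[
\m_{r^{d_j}}(\psi_{U_j})\geqslant\delta'[G:U_j]=\delta'd_j[F:U_j\cap F].
\]
The matrices $A_U$ have uniformly bounded norm, so each eigenvalue of $\psi_{U_j}$ contributes at most a constant multiple of $d_j$ to the left hand side. The number of normalised eigenvalues greater than $r$ is therefore at least a constant multiple of $[F:U_j\cap F]$. Finally, $\rk(U_j\cap F)\leqslant\rk(F)\cdot[F:U_j\cap F]$. \qed

\subsection{Proof of Theorem \ref{main}}

If (1) fails, then $\psi$ is polynomially growing \cite{BH92}. In that case (2) fails by \cite{Cl17}. So does (3), by \cite{AHK24}, since a cofinal chain in a residually finite group is a Farber chain.

Suppose that (1) holds. As in the previous proof, Theorem \ref{thm:spectrum}(2) with $r=1$ gives a finite index subgroup $G'$ such that every finite index subgroup of $G$ contains a finite index subgroup $U\lhd G'$ with $\m_1(A_U)\geqslant\frac12[G':U]$. Choose a cofinal chain of such subgroups. Then \eqref{eq:torsion} and Lemma \ref{lem:semicontinuity} give
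\[
-\rho^{(2)}(G)\geqslant\frac1{2[G:G']}>0 ,
\]
which is (2).

For (3), let $U$ be such a subgroup, with $\pi(U)=d\Z$. The subgroup $U^{(n)}=U\cap\pi^{-1}(nd\Z)$ is normal in $G'$, has index $n$ in $U$, and satisfies $H_1(U^{(n)};\Z)\cong\Z\oplus\operatorname{coker}(\psi_U^n-I)$. Torsion growth in cyclic covers is given by the Mahler measure of the characteristic polynomial \cite{SW02,Le14}, that is,
\[
\limsup_{n\to\infty}\tfrac1n\log|H_1(U^{(n)};\Z)_{\mathrm{tors}}|=\m_1(\psi_U).
\]
By \eqref{eq:monodromy}, there is thus an $n$ with $\log|H_1(U^{(n)};\Z)_{\mathrm{tors}}|\geqslant\frac14[G':U^{(n)}]$. Since subgroups with this property can be found inside any finite index subgroup of $G$, we may choose a cofinal chain of them inductively. \qed

\subsection{Proof of Theorem \ref{thm:hyperbolic}}

Let $F_0\leqslant F$ be a non-trivial free factor of least rank such that $\psi^p(F_0)$ is conjugate into $F_0$ for some $p\geqslant1$. Replacing $\psi$ by $\psi^p$ passes to a finite index subgroup, and composing with an inner automorphism does not change the mapping torus. So we may assume that $\psi(F_0)\leqslant F_0$.

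By minimality, $\psi|_{F_0}$ is irreducible. It is therefore represented by a train track map $f_0\colon\Gamma_0\to\Gamma_0$ with irreducible transition matrix \cite{BH92,DV96}. The group $G_0=M(\psi|_{F_0})$ embeds in $G=M(\psi)$. It contains no Baumslag--Solitar subgroup, so it is hyperbolic \cite{Mu21}. The spectral radius of the transition matrix is greater than $1$, since otherwise $f_0$ would be a graph automorphism and $G_0$ would contain $\Z^2$.

Hagen--Wise \cite{HW16} proved that a hyperbolic mapping torus of an irreducible free group monomorphism acts freely and cocompactly on a CAT(0) cube complex. So $G_0$ is virtually special. The flow graph $\D_{f_0}$ is unambiguous, because the paths $f_0^n(e)$ are immersed. If $A_0$ is its signed adjacency operator, then $\log\det_{G_0}(I-A_0)>0$ by Theorem \ref{thm:spectrum}(2) and Lemma \ref{lem:semicontinuity}.

Attach loops to $\Gamma_0$ and extend $f_0$ to a representative $f$ of $\psi$. The signed adjacency operator $A$ of $\D_f$ is block triangular. One diagonal block is induced from $A_0$. The other, $A_1$, is the operator of the flow graph spanned by the lifts of the new edges. Since $G$ is residually finite \cite{BS05}, Lemma \ref{lem:semicontinuity} gives $\log\det_G(I-A_1)\geqslant0$. By \eqref{eq:torsion} and \cite[Theorem 3.14]{Lu02},
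\[
-\rho^{(2)}(G)=\log{\det}_{G_0}(I-A_0)+\log{\det}_G(I-A_1)>0 .
\]
This completes the proof. \qed

\subsection{Proofs of the corollaries}

We use two facts from \cite{Lin25} about a mapping torus $G$ of a free group of any rank. First, as a consequence of \cite{FH99}, every non-cyclic finitely generated subgroup of $G$ with Euler characteristic zero is a mapping torus of a non-trivial finitely generated free group. Second, if $G$ is hyperbolic, then it is locally quasi-convex exactly when it contains no such mapping torus \cite[Corollary 1.2]{Lin25}.

\begin{proof}[Proof of Corollary \ref{cor:lqc}]
If $G$ is not locally quasi-convex, then it contains a mapping torus of a non-trivial finitely generated free group. This subgroup is $L^2$-acyclic. It is hyperbolic by \cite{Mu21}, so it has non-zero $L^2$-torsion by Theorem \ref{thm:hyperbolic}.

Conversely, a finitely generated $L^2$-acyclic subgroup has Euler characteristic zero, and it is not cyclic if its $L^2$-torsion is non-zero. It is then a mapping torus as above, so $G$ is not locally quasi-convex.
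\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:onerelator}]
The group $G$ is torsion-free and not cyclic, and its presentation complex is aspherical with Euler characteristic zero. By \cite{OAI26} it has a free-by-cyclic subgroup of finite index. By the first fact above, this subgroup is a mapping torus of a non-trivial finitely generated free group. Now apply Theorem \ref{thm:hyperbolic} and the multiplicativity of $L^2$-torsion.
\end{proof}

\end{document}
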